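\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\FF}{\mathbb F}
\newcommand{\gl}{\mathfrak{gl}}\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}\newcommand{\n}{\mathfrak n}\newcommand{\fu}{\mathfrak u}
\newcommand{\fl}{\mathfrak l}\newcommand{\fz}{\mathfrak z}\newcommand{\fr}{\mathfrak r}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fv}{\mathfrak v}
\newcommand{\so}{\mathfrak s}
\newcommand{\W}{\mathcal W}\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
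\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cY}{\mathcal Y}
\newcommand{\sC}{\mathsf C}\newcommand{\sr}{\mathsf r}\newcommand{\sse}{\mathsf s}
\newcommand{\sj}{\mathsf j}\newcommand{\bA}{\mathbf A}
\newcommand{\ve}{\varepsilon}\newcommand{\vt}{\vartheta}
\newcommand{\fst}[1]{\underline{#1}}\newcommand{\lst}[1]{\overline{#1}}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\col}{col}\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\str}{str}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\eu}{eu}

\begin{document}
\title[Affine $W$-superalgebras and shifted affine super Yangians]
{Affine $W$-superalgebras of type A via shifted affine super Yangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\W$ be the affine $W$-superalgebra attached to $\gl_{M|N}$ and an
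arbitrary even nilpotent element with at least two Jordan blocks. We
construct a homomorphism from a shifted affine super Yangian to the completed
tensor product of the current algebra of $\W$ with an explicit Weyl--Clifford
algebra. Its image is dense at all levels but one. For $\gl_M$ we deduce the
AGT relation between Whittaker vectors and the partition function of pure gauge
theory with a surface defect of arbitrary type.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Yangians are among the main tools in the study of $W$-algebras. Brundan and
Kleshchev found a parabolic presentation of $Y(\gl_M)$ for every composition of
$M$ \cite{BK1}. They used it to realize each finite $W$-algebra of type A as a
quotient of a shifted Yangian \cite{BK2}. Peng extended the presentations to
$Y(\gl_{M|N})$ with an arbitrary $01$-sequence \cite{Pe1}, and then obtained the
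corresponding realization of finite $W$-superalgebras \cite{Pe2}. For the
representation theory of these superalgebras, see \cite{LP,CW}.

One expects an analogous relation between \emph{affine} $W$-algebras and
shifted affine Yangians. The main reason is the AGT correspondence with surface
defects. Braverman, Feigin, Finkelberg and Rybnikov \cite{BFFR}, Wyllard
\cite{Wy}, and Kanno and Tachikawa \cite{KT} predicted that the instanton
partition function with a defect of type $(p_1,\dots,p_n)$ is the norm of a
Whittaker vector for the affine $W$-algebra of a nilpotent element with Jordan
blocks $p_1,\dots,p_n$. The finite analogue was proved in \cite{BFFR} by means
of \cite{BK2}. Related conjectures on affine Laumon spaces and shifted affine
Yangians appear in \cite{CDM,Bu}.

The goal of this article is to establish the affine relation for arbitrary
block sizes and parities. Let $\W$ be the $W$-superalgebra of $\gl_{M|N}$ at
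level $k$, for an even nilpotent element with $n\ge2$ Jordan blocks. Our main
result (Theorem \ref{main}) is a homomorphism
\[
Y_p(\so)\longrightarrow \cA\,\widehat\otimes\,U(\W),
\]
whose image is dense except at one value of $k$. Here $Y_p(\so)$ is the affine
super Yangian with shifts $p_{a+1}-p_a$, and $U(\W)$ is the current algebra of
$\W$. The factor $\cA$ is an explicit Weyl--Clifford algebra, which is trivial
exactly when all $p_a$ are equal. It appears because the lengths cannot increase
all the way around a cyclic Dynkin diagram, and wherever $p_a>p_{a+1}$ two
Drinfeld generators have a nonzero scalar supercommutator. As an application we
prove the predicted equality of partition functions for all $p_1,\dots,p_n$ with
$n\geq 2$ (Theorem \ref{agt}).

The idea is as follows. We arrange the currents of $\widehat{\gl}_{M|N}$ in a
doubly infinite periodic matrix $A$. Every period of the block Gauss
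decomposition of $u+A$ satisfies the parabolic relations of \cite{Pe1}. The
corner entries of the blocks act on a space $\Phi(V)$ of Whittaker vectors in a
module $V$, and there they satisfy the relations of $Y_p(\so)$. We then show
that $\Phi(V)$ is the tensor product of a Fock space and the Drinfeld--Sokolov
reduction of $V$. Finally we compare the two actions in a filtration under which
the affine superalgebra becomes a Heisenberg superalgebra. No explicit formulas
for the generators of $\W$ are needed.

Several special cases were known. The AGT relation is due to Braverman \cite{Br}
when all $p_a=1$. For $n=1$ it is due to Schiffmann and Vasserot \cite{SV} and
to Maulik and Okounkov \cite{MO}; see also \cite{BFN}. In the rectangular case,
where all $p_a$ are equal, Ueda \cite{Ue1} constructed a homomorphism with dense
image from the unshifted affine super Yangian, and Negu\c t \cite{Ne} studied a
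$q$-deformed AGT correspondence. Ueda also mapped affine Yangians to certain
non-rectangular $W$-algebras \cite{Ue2}. To our knowledge, neither of our two
theorems was known for general block sizes.

We also borrow several ideas. Corner entries of a half-infinite resolvent were
used for $\widehat{\gl}_1$ by Nazarov and Sklyanin \cite{NS}, and
quasideterminants for finite $W$-algebras by De Sole, Kac and Valeri \cite{DKV}.
The filtration arguments follow Gan and Ginzburg \cite{GG} and Losev \cite{Lo}.
The comparison of two Whittaker functors is a form of root exchange, as in
\cite{GGS,Ra}. We do not determine the kernel of our homomorphism, and we do not
treat the conjecture of \cite{BFFR} on intersection cohomology.

The article is organized as follows. Section 2 introduces the algebras. Section
3 constructs the affine parabolic generators, and Section 4 compares three
Whittaker functors. In Section 5 we derive the relations of $Y_p(\so)$. The main
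theorem is stated and proved in Section 6, and Section 7 contains the
application to $\gl_M$.

\section{Preliminaries}

\subsection{The affine Lie superalgebra}
Fix $n\ge2$, a $01$-sequence $\so$ of length $n$, positive integers
$p=(p_1,\dots,p_n)$, and $k\in\C$. Extend $\so$ and $p$ periodically to $\Z$.
Let $|a|$ be the $a$-th digit of $\so$, and put $\sigma_a=(-1)^{|a|}$.

A \emph{box} is a pair $x=(a,i)$ with $a\in\Z$ and $1\le i\le p_a$. We write
$\row x=a$, $\col x=i$, $|x|=|a|$ and $\sigma_x=\sigma_a$. The first and last
boxes of row $a$ are $\fst a=(a,1)$ and $\lst a=(a,p_a)$. Put
$\vt(a,i)=(a+n,i)$. For rows, $\equiv$ means congruence modulo $n$. For boxes, it
means equality up to a power of $\vt$.

The boxes in rows $1,\dots,n$ index a homogeneous basis of $\C^{M|N}$, and hence
the matrix units $\mathsf e_{xy}$ of $\g=\gl_{M|N}$. Let $L\g=\g[t,t^{-1}]$. Let
$U$ be the superalgebra generated by $L\g$ with the relations
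\[
[\xi t^r,\xi't^s]=[\xi,\xi']t^{r+s}
+r\delta_{r+s,0}\bigl(k\str(\xi\xi')+\str\xi\,\str\xi'\bigr).
\]
For $x,y$ in rows $1,\dots,n$, set
$A_{\vt^rx,\vt^sy}=\sigma_x\mathsf e_{xy}t^{s-r}-kr\delta_{xy}\delta_{rs}$. Then
$A_{\vt x,\vt y}=A_{xy}-k\delta_{xy}$ for all boxes $x,y$, and the relations
become
\begin{multline}\label{AA}
[A_{zy},A_{xq}]=(-1)^{|z||y|+|z||x|+|y||x|}\sum_{r\in\Z}
\bigl(\delta_{x,\vt^ry}A_{\vt^rz,q}-\delta_{q,\vt^rz}A_{x,\vt^ry}\bigr)\\
+\sum_{m\in\Z}m\,\delta_{y,\vt^mz}\,\delta_{x,\vt^mq}.
\end{multline}
When $A_{xy}$ is viewed in $L\g$, its scalar term is dropped. We use two
gradings,
\[
\deg A_{xy}=\row x-\row y,\qquad \hgt A_{xy}=\col y-\col x .
\]
Let $\fu^+$, $\fl$, $\fu^-$ be the parts of $L\g$ of negative, zero and positive
degree. For a homogeneous subspace $\fa\subset L\g$, let $\fa^+,\fa^0,\fa^-$ be
its intersections with these parts. Note that $\fl=\bigoplus_{a=1}^n\gl_{p_a}$
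is even.

All modules are graded supermodules with degrees bounded below. The
\emph{degreewise completion} of a graded algebra $R$ is
$\widehat R=\bigoplus_j\varprojlim_D(R/RR_{<-D})_j$. It acts on every module.

Define $\chi\in(L\g)^*$ by $\chi(A_{(a,i+1),(a,i)})=-1$, with $\chi$ vanishing
on the other $A_{xy}$. It is dual to an even nilpotent element of $\g$ with
Jordan blocks $p_1,\dots,p_n$. Every even nilpotent orbit with $n$ blocks arises
in this way. We need the following subalgebras of $L\g$:
\begin{align*}
\n&=\langle A_{xy}\mid \col x>\col y\rangle,\\
\m^+&=\langle A_{xy}\mid \row x<\row y,\ y\text{ is not a last box}\rangle,\\
\m^-&=\langle A_{xy}\mid \row x>\row y,\ x\text{ is not a first box}\rangle.
\end{align*}
Both $\m^\pm$ are stable under $\n^0$, and $\n^-\subset\m^-$. The form $\chi$ is
a character of $\n$ and of $\m:=\m^+\oplus\n^0$.

Put $(a,i)^*=(a,p_a+1-i)$. By \eqref{AA}, the rule $\tau(A_{xy})=A_{y^*x^*}$
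defines an anti-automorphism of $\widehat U$, which reverses products without
signs. It preserves $\chi$ and $\n^0$, and it exchanges $\m^+$ and $\m^-$.

\subsection{The shifted affine super Yangian}
Put $\alpha=k+\sum_{a=1}^n\sigma_a(p_a-1)$.

\begin{definition}\label{defY}
The superalgebra $Y_p(\so)$ is generated by the coefficients of the series
\[
g_a(u)=u^{-p_a}+\sum_{r>p_a}g_a^{(r)}u^{-r},\quad
e_a(u)=\sum_{r\ge1}e_a^{(r)}u^{-r},\quad f_a(u)=\sum_{r\ge1}f_a^{(r)}u^{-r}
\qquad(a\in\Z).
\]
Here $g_a$ is even, and $e_a,f_a$ have parity $|a|+|a+1|$. The degrees of
$g_a,e_a,f_a$ are $0,-1,1$. Write
$g_a(u)g_{a+1}(u)^{-1}=\sum_r\psi_a^{(r)}u^{-r}$. We impose
$z_{a+n}(u)=z_a(u-\alpha)$ for $z=g,e,f$, and
\begin{equation}\label{EF}
[e_a^{(r)},f_b^{(s)}]=-\delta_{ab}\,\sigma_{a+1}\psi_a^{(r+s-1)}
\qquad(1\le a,b\le n).
\end{equation}
Say that $g_a$ involves row $a$, and that $e_a$ involves rows $a$ and $a+1$.
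Whenever all the rows involved lie among $n$ consecutive rows, we also impose
\begin{gather}
[g_a(u),g_b(v)]=0,\label{R1}\\
(u-v)[g_a(u),e_b(v)]=\sigma_a(\delta_{ab}-\delta_{a,b+1})
\bigl(e_b(u)-e_b(v)\bigr)g_a(u),\label{R2}\\
(u-v)[e_b(u),e_b(v)]=\sigma_{b+1}\bigl(e_b(u)-e_b(v)\bigr)^2,\label{R3}\\
[e_b^{(r+1)},e_{b+1}^{(s)}]-[e_b^{(r)},e_{b+1}^{(s+1)}]
=\sigma_{b+1}e_b^{(r)}e_{b+1}^{(s)},\label{R4}\\
[e_a(u),e_b(v)]=0\quad\text{if }a-b>1,\label{R5}\\
[e_a(u),[e_a(v),e_b(w)]]+[e_a(v),[e_a(u),e_b(w)]]=0
\quad\text{if }a-b=\pm1,\label{R6}\\
[[e_{b-1}(u),e_b^{(1)}],[e_b^{(1)},e_{b+1}(v)]]=0
\quad\text{if $e_b$ is odd},\label{R7}
\end{gather}
together with the relations obtained from these by replacing $e$ with $f$ and
reversing all products.
\end{definition}

With $d_a=g_a^{-1}$, these are the Drinfeld-type relations of \cite{Pe1},
shifted and placed on a cycle. For $n\ge4$, and for $n=3$ with $\so$ constant,
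this is the usual shifted affine (super) Yangian. In the remaining cases one
customarily adds relations among $e$'s, and among $f$'s, that involve every node
of the cycle. We neither use nor verify those.

\subsection{The $W$-superalgebra}
The grading $\hgt$ of $\g$ is even and good for our nilpotent element. Let $\W$
be the associated $W$-superalgebra at the above level \cite{KRW,KW}. Let
$\fz\subset L\g$ be the loop algebra of the centralizer of the nilpotent
element.

Attach ghosts $\varphi^\xi,\psi_\xi$ to a homogeneous basis $\{\xi\}$ of $\n$.
Let $\mathcal G$ be the ghost module generated freely from a vacuum $|0\rangle$
by the $\varphi^\xi$ with $\xi\in\n^+\oplus\n^0$ and the $\psi_\xi$ with
$\xi\in\n^-$. For a $U$-module $V$, the BRST complex is
$C(V)=\mathcal G\otimes V$, with differential
\[
d=\sum_\xi\pm\,\varphi^\xi\bigl(\xi-\chi(\xi)\bigr)
+(\text{terms }\varphi^\xi\varphi^{\xi'}\psi_{[\xi,\xi']}).
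\]
This is the usual complex, twisted by the spectral flow along $\hgt$. So
$H(V):=H^0(C(V))$ is a $\W$-module.

For $\xi\in L\g$ with $\hgt\xi\ge0$, let $\hat\xi$ be the corresponding mode of
the BRST current. It equals $\xi$ plus a ghost bilinear and possibly a scalar.
These modes and $1$ span a Lie superalgebra. Give $\hat\xi$ the \emph{Kazhdan
degree} $\hgt\xi+1$.

By \cite[Theorem 4.1]{KW}, $\W$ is freely generated by one field for each
element of a homogeneous basis of the centralizer. Each field is the
corresponding current plus normally ordered products of currents and their
derivatives, of the same conformal weight. The proof in \cite{KW} applies
without change to $\gl_{M|N}$ and our invariant form. Thus the modes of the
generators are indexed by a homogeneous basis of $\fz$, and
\begin{equation}\label{Wmode}
W_\xi=\hat\xi+\Bigl(\begin{array}{l}
\text{monomials of length $\ge2$ and Kazhdan degree $\le\hgt\xi+1$,}\\
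\text{and monomials of Kazhdan degree $\le\hgt\xi$}\end{array}\Bigr).
\end{equation}
We choose the generators to be weight vectors for the centre of $\fl$. The
current algebra $U(\W)$ is then graded by $\deg W_\xi=\deg\xi$.

Finally, put
\[
\fb=\langle A_{\fst c,(a,i)}\mid 1\le a\le n,\ c>a,\ 1\le i\le p_a-p_c\rangle,
\qquad \FF=S(\fb),
\]
where $S$ denotes the supersymmetric algebra. Let $\cA$ be the Weyl--Clifford
algebra of multiplications and derivatives on $\FF$. We write
$\cA\,\widehat\otimes\,U(\W)$ for the degreewise completion of the tensor
product.

\section{Parabolic generators}

Let $A_{\le a}$ be the submatrix of $A=(A_{xy})$ on the boxes in rows $\le a$. A
\emph{column of height $a$} in a module $V$ is a finitely supported family
$w=(w_x)_{\row x\le a}$ of vectors of $V$. Since $V$ is bounded below,
$A_{\le a}$ acts on such columns. Hence
$\Gamma_a(u)=(u+A_{\le a})^{-1}$ has entries in $\widehat U[[u^{-1}]]$. Define
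\begin{gather*}
D'_{a;ij}(u)=\Gamma_a(u)_{(a,i),(a,j)},\\
E_{a;ij}(u)=\sum_{\row x\le a}\Gamma_a(u)_{(a,i),x}A_{x,(a+1,j)},\qquad
F_{a;ij}(u)=\sum_{\row x\le a}A_{(a+1,i),x}\Gamma_a(u)_{x,(a,j)}.
\end{gather*}

\begin{proposition}\label{rtt}
For any $c$, let $T(u)$ be the block of $u(u-A_{\le c})^{-1}$ on the boxes in
rows $c-n+1,\dots,c$. Then $T(u)$ satisfies the RTT relation of $Y(\gl_{M|N})$.
\end{proposition}

\begin{proof}
Let $\bA_{rs}=(A_{\vt^{-r}x,\vt^{-s}y})$, where $x,y$ run over the boxes in
these rows. View it in $\operatorname{End}\C^{M|N}\otimes U$ with the usual sign
convention, and let $P$ be the super permutation. Then
$\bA_{r+1,s+1}=\bA_{rs}+k\delta_{rs}$.

We consider matrices whose entries are indexed by pairs $(r,r'),(s,s')$ of
non-negative integers. The matrices $\bA_1$ and $\bA_2$ act on the first and the
second index. Put $\delta=\delta_{r+r',s+s'}$. By \eqref{AA}, the entry of
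$[\bA_1,\bA_2]$ is
\[
\mathsf a-\mathsf b+(r-s)\delta,\qquad\text{where}\quad
\mathsf a=P\bA_{2;r+r'-s,s'},\quad \mathsf b=\bA_{2;r',s+s'-r}P .
\]
Let $Q,\Pi,Q'$ have the entries $[s<r']\delta P$, $[s=r']\delta P$ and
$[s>r']\delta P$, where $[\,\cdot\,]$ is the indicator of a condition. With
$\mathsf c=k(s-r')[s>r']\delta P$, matrix multiplication gives these entries:
\begin{align*}
Q\bA_2&:[s<r']\mathsf a,&\Pi\bA_2&:[s=r']\mathsf a,&
\bA_1Q'&:[s>r']\mathsf a+\mathsf c,\\
\bA_2Q&:[r<s']\mathsf b,&\bA_2\Pi&:[r=s']\mathsf b,&
Q'\bA_1&:[r>s']\mathsf b+\mathsf c .
\end{align*}
The entries of $[Q,Q']$ and $[\Pi,Q']$ are $\delta\,(r'-s'-\sgn(r'-s'))$ and
$\delta\sgn(r'-s')$. It follows that $Z_1=\bA_1-Q$ and $Z_2=\bA_2-Q'$ satisfy
\[
[Z_1,Z_2]=[\Pi,Z_2],\qquad \Pi Z_1\Pi=Z_2 .
\]
These two identities give
$(u-v+\Pi)(u-Z_1)(v-Z_2)=(v-Z_2)(u-Z_1)(u-v+\Pi)$. Therefore the resolvents
$R_1=(u-Z_1)^{-1}$ and $R_2=(v-Z_2)^{-1}$ satisfy
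\[
(u-v-\Pi)R_1R_2=R_2R_1(u-v-\Pi).
\]
Take the entry at $(0,0),(0,0)$. The matrix $Q$ vanishes when $r'=0$ or $s'=0$,
and $Q'$ vanishes when $r=0$ or $s=0$. So neither contributes, and we obtain
$(u-v-P)T_1(u)T_2(v)=T_2(v)T_1(u)(u-v-P)$.
\end{proof}

The matrix $T(-u)^{-1}$ also satisfies the RTT relation \cite[Proposition
4.1]{Pe1}. Up to the factor $u$, it is the Schur complement of the earlier rows
in $u+A_{\le c}$. By block inversion, its parabolic generators for the
composition into rows are our $D'_a,E_a,F_a$, with $D'_a$ multiplied by $u$.
Thus \emph{these series satisfy the parabolic relations of \cite{Pe1} on any $n$
consecutive rows}.

We record what we need from \cite[Propositions 5.1 and 7.1, Lemmas 6.1, 6.3 and
6.4]{Pe1}. For $c=b+1$,
\begin{align}
(u-v)[D'_{b;ij}(u),E_{b;hl}(v)]
&=\sigma_b\bigl(E_{b;il}(u)-E_{b;il}(v)\bigr)D'_{b;hj}(u),\label{P1}\\
(u-v)[E_{b;ij}(u),D'_{c;hl}(v)]
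&=\sigma_c\delta_{hj}\sum_q\bigl(E_{b;iq}(u)-E_{b;iq}(v)\bigr)D'_{c;ql}(v),
\label{P2}\\
(u-v)[E_{b;ij}(u),E_{c;hl}(v)]
&=\sigma_c\delta_{hj}\Bigl(\sum_qE_{b;iq}(u)E_{c;ql}(v)+S_{il}(u)+S'_{il}(v)\Bigr),
\label{P3}
\end{align}
where $S$ and $S'$ each depend on one variable only. In addition:
\begin{itemize}
\item series that involve disjoint sets of rows supercommute;
\item $[D'_{a;ij}(u),D'_{a;ij}(v)]=0$;
\item each entry of $E_b$ satisfies \eqref{R3};
\item the entries of the $E$'s satisfy \eqref{R6} and \eqref{R7}.
\end{itemize}

\section{Whittaker functors}

Let $\cC$ be the category of $U$-modules on which $\xi-\chi(\xi)$ is locally
nilpotent for all $\xi\in\n^0$. For $V\in\cC$, put
\begin{align*}
\Phi(V)&=\{v\in V\mid \xi v=\chi(\xi)v\text{ for all }\xi\in\m\},\\
\Phi'(V)&=\{v\in V/\m^-V\mid \xi v=\chi(\xi)v\text{ for all }\xi\in\n^0\}.
\end{align*}
In this section we compare $\Phi$, $\Phi'$ and $H$.

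\subsection{A filtration}
Filter $U$ by giving $\xi-\chi(\xi)$ the filtration degree $\hgt\xi+\frac12$,
for homogeneous $\xi\in L\g$. By the PBW theorem, $\gr U$ is generated by $L\g$
with the Heisenberg relations
\[
[\xi,\xi']=\omega(\xi,\xi'):=\chi([\xi,\xi']).
\]
The form $\omega$ pairs opposite degrees, and heights with sum $-1$. Its radical
is $\fz$. It pairs only opposite blocks of $A$, and
\[
\omega\bigl(A_{(c,j),(a,i)},A_{(a,i'),(c,j')}\bigr)
=\sigma_a(\delta_{jj'}\delta_{i',i+1}-\delta_{ii'}\delta_{j,j'+1}).
\]
This formula has three consequences.
\begin{itemize}
\item In the block $(c,a)$, the space $\fz$ has the basis
$\sum_jA_{(c,j),(a,j+r)}$, where $\max(0,p_a-p_c)\le r<p_a$.
\item We have $\fu^-=\m^-\oplus\fb\oplus\fz^-$.
\item The pairing between $\m^+$ and $\m^-$ is triangular in each block, and
hence perfect.
\end{itemize}
Choose a homogeneous complement $\fv$ to $\fz$ in $L\g$. It contains $\n$. Write
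$\fv^0=\n^0\oplus\fa^0$, where $\fa^0$ has non-negative height. Let $\fr$ be the
$\omega$-orthogonal complement of the symplectic subspace
$\m\oplus\m^-\oplus\fa^0$. Then $\fr^\pm\cong\fu^\pm/\m^\pm$ and
$\fr^0=\fz^0$.

Let $V\in\cC$ be finitely generated, and filter it by applying the filtration of
$U$ to a finite set of homogeneous generators. Only finitely many PBW monomials
in $\fu^+$ and in the shifted elements of $\n^0$ act nontrivially on a
generator. The other elements of $\fl$ have positive filtration degree. So the
filtration is bounded below in each degree of $V$. In particular,
$\fu^+\oplus\n^0$ acts locally nilpotently on $\gr V$.

The Stone--von Neumann theorem, applied to $\m\oplus\m^-\oplus\fa^0$ and to
$\fv$, gives
\begin{equation}\label{SvN}
\gr V=S(\m^-\oplus\fa^0)\otimes(\gr V)^{\m}=S(\fv^-\oplus\fa^0)\otimes V',
\qquad V':=(\gr V)^{\fv^+\oplus\n^0}.
\end{equation}
Since $\fv^-\cong\fu^-/\fz^-\cong\m^-\oplus\fb$, it follows that
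\begin{equation}\label{SvN2}
(\gr V)^\m\cong(\gr V/\m^-\gr V)^{\n^0}\cong S(\fb)\otimes V'
\end{equation}
as $\fr$-modules. In the last description, $\fz$ acts on $V'$, the space $\fb$
acts by multiplication, and $\fr^+\cap\fv$ acts by all the derivatives on
$S(\fb)$.

\subsection{Comparison}
For a cocycle $z\in C^0(V)$, let $z_0\in V$ be its component along $|0\rangle$.
Since $[\n^0+\n^-,\n^-]\subset\n^-$, the cubic terms of $d$ contribute neither
to the $|0\rangle$-component of a coboundary nor to the
$\varphi^\xi|0\rangle$-component of $dz$ for $\xi\in\n^0$. Thus
$z_0\in\n^-V$ if $z$ is a coboundary, and $(\xi-\chi(\xi))z_0\in\n^-V$ for every
cocycle $z$ and every $\xi\in\n^0$. As $\n^-\subset\m^-$, we obtain a natural map
\[
\eta:H(V)\to\Phi'(V),\qquad z\mapsto z_0 .
\]

\begin{proposition}\label{compare}
Let $V\in\cC$.
\begin{enumerate}
\item $H^i(\m,V\otimes\chi^{-1})=0$ for $i>0$. In particular, $\Phi$ is exact.
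\item The natural map $\Phi(V)\to\Phi'(V)$ is bijective.
\item Suppose that $V$ is finitely generated. Then the map in (2) is a filtered
isomorphism, and $\gr\Phi(V)=(\gr V)^\m$. Moreover $\gr H(V)=V'$, and
$\gr\eta$ is the inclusion of $1\otimes V'$ in \eqref{SvN2}.
\end{enumerate}
\end{proposition}

\begin{proof}
Passing to direct limits, we may assume that $V$ is finitely generated. We use
the following standard fact. Suppose a complex has an exhaustive filtration,
bounded below in each degree, and its associated graded complex has only zeroth
cohomology. Then the complex has only zeroth cohomology, and
$\gr H^0=H^0(\gr)$.

Give $\psi_\xi$ and $\varphi^\xi$ the filtration degrees
$\pm(\hgt\xi+\frac12)$, and do the same for chains and cochains of Lie
superalgebras. The terms of a differential that contain structure constants
lower the filtration by $\frac12$. So every associated graded complex below is a
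Koszul complex for operators that, by \eqref{SvN}, are multiplications or
derivatives in independent variables.

For the cohomology of $\m$, this gives (1) and $\gr\Phi(V)=(\gr V)^\m$. For the
homology of $\m^-$, it gives $\gr(V/\m^-V)=\gr V/\m^-\gr V$. For the cohomology
of $\n^0$ with values in $V/\m^-V$, it gives
$\gr\Phi'(V)=(\gr V/\m^-\gr V)^{\n^0}$. Now (2) follows from \eqref{SvN2}.

In $\gr C(V)$, the space $\n^-$ acts by multiplication. The space
$\n^+\oplus\n^0$ acts by the derivatives in the remaining variables of
$\fv^-\oplus\fa^0$. Hence the cohomology is $|0\rangle\otimes V'$, which proves
(3).
\end{proof}

From now on we identify $\Phi$ with $\Phi'$. Let $\cY$ be the algebra spanned by
the homogeneous operators on $\Phi$ that commute with all homogeneous
$U$-module maps.

Let $J^+$ be the closure of $\widehat U\m^+$ in $\widehat U$. A homogeneous
element lies in $J^+$ if and only if it kills $V^{\m^+}$ for every $U$-module
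$V$; to see this, take $V=U/(U\m^++UU_{<-D})$. Elements of $\tau(J^+)$ map $V$
into $\m^-V$. We therefore have the following principle.

\begin{remark}\label{tau}
Suppose that $y\in\widehat U$ preserves every $V^{\m^+}$ and commutes there with
$\n^0$. Then $y$ acts on $\Phi$ and $\tau(y)$ acts on $\Phi'$, so both define
elements of $\cY$. Any identity among such elements $y$ that holds on every
$V^{\m^+}$ gives the reversed identity among the $\tau(y)$ in $\cY$.
\end{remark}

\section{The Drinfeld relations}

Define $\nu_a$ by $\nu_0=0$ and $\nu_a-\nu_{a-1}=\sigma_a(p_a-1)$. Put
\[
X_a=\nu_a-A_{\le a},\qquad G_a(u)=(u-X_a)^{-1}=\Gamma_a(u-\nu_a).
\]
Under the shift $\vt$ we have $X_{a+n}=X_a+\alpha$.

For a column $w$ of height $a$ and $b\le a$, put $\pi_bw=w_{\lst b}$. For
$v\in V$ and $c>a$, let $\iota_av$ be the column with the single entry $v$ at
$\fst a$, and let $\varpi_cv=(A_{x\lst c}\,v)_{\row x\le a}$. Set
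\[
g_a(u)=\pi_aG_a(u)\iota_a,\qquad \cE_{ac}(u)=\pi_aG_a(u)\varpi_c,\qquad
\cF_{ca}(u)=\tau\bigl(\cE_{ac}(u)\bigr),
\]
and $e_a=\cE_{a,a+1}$, $f_a=\cF_{a+1,a}$. Thus $g_a,e_a,f_a$ are the corner
entries $D'_{a;p_a,1}$, $E_{a;p_a,p_{a+1}}$ and $F_{a;1,1}$, evaluated at
$u-\nu_a$. We have $\tau(g_a)=g_a$. In all these series, increasing the row
indices by $n$ amounts to replacing $u$ with $u-\alpha$. The purpose of this
section is to prove the following.

\begin{proposition}\label{hom}
The series $g_a,e_a,f_a$ act on $\Phi$ and define a homomorphism
$Y_p(\so)\to\cY$.
\end{proposition}

\subsection{Invariant columns}
Let $\xi=A_{zy}$ with $z\ne y$ and $\row z\le\row y$. Let it act on columns of
height $a$ by
\[
(\xi\cdot w)_x=(-1)^{|\xi||x|}\Bigl((\xi-\chi(\xi))w_x
-\sigma_y\sum_r\delta_{x,\vt^ry}\,w_{\vt^rz}\Bigr).
\]
Substituting \eqref{AA} and cancelling terms, we find
\begin{equation}\label{cov}
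\bigl(\xi\cdot A_{\le a}w-A_{\le a}(\xi\cdot w)\bigr)_x
=-(-1)^{|z||y|}{\sum_r}'A_{x,\vt^ry}\,w_{\vt^rz}
+\sum_mm\,\delta_{y,\vt^mz}\,w_{\vt^{-m}x}.
\end{equation}
Here $\sum'$ runs over the $r$ with $\row\vt^rz\le a<\row\vt^ry$.

Let $\sC_a^+(V)$ be the space of columns of height $a$ killed by the $A_{zy}$ in
$\m^+$. Let $\sC_a(V)$ be the subspace killed by those in $\n^0$ as well. Thus
$\sC_a(V)$ consists of the $\m$-maps to $V\otimes\chi^{-1}$ from a truncation of
the vector representation. Let $\sr$ be the restriction of columns from height
$a$ to height $a-1$.

\begin{lemma}\label{columns}
The operator $X_a$ preserves $\sC_a^+(V)$. The maps $\iota_a$ and $\varpi_c$ send
$V^{\m^+}$ to $\sC_a^+(V)$, and $\pi_b$ sends $\sC_a^+(V)$ to $V^{\m^+}$. All of
them commute with $\n^0$ on these spaces. Moreover, on $\sC_a^+(V)$,
\begin{equation}\label{res}
\sr X_a=X_{a-1}\sr-\varpi_a\pi_a,\qquad
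\sr G_a=G_{a-1}(\sr-\varpi_a\pi_aG_a).
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi=A_{zy}\in\m^+$ and $w\in\sC_a^+(V)$. Each $A_{x,\vt^ry}$ in \eqref{cov}
lies in $\m^+$. By the invariance of $w$, the terms of $\sum'$ vanish unless
$y=\vt^mz$ for some $m$. In that case there are $m$ terms, and each contributes
$-w_{\vt^{-m}x}$. So the right-hand side of \eqref{cov} vanishes. For
$\xi\in\n^0$, both sums in \eqref{cov} are empty.

The claims on $\iota_a$ and $\pi_b$ follow from the definitions. For
$\varpi_c$, compute $[\xi,A_{x\lst c}]$ by \eqref{AA}. The first term is the one
required by the action on columns. The second lies in $\m^+$, and there is no
scalar term.

If $\row x<a$ and $y$ is a box of row $a$ other than the last, invariance gives
$A_{xy}w_y=\sigma_aw_x$. This proves the first identity in \eqref{res}, and the
second follows from it.
\end{proof}

By Remark \ref{tau}, the coefficients of $g_a$, $\cE_{ac}$ and $\cF_{ca}$ define
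elements of $\cY$.

\begin{lemma}\label{borel}
The relations \eqref{R1}--\eqref{R7} and their counterparts for $f$ hold in
$\cY$.
\end{lemma}

\begin{proof}
By Remark \ref{tau}, it suffices to prove \eqref{R1}--\eqref{R7} modulo $J^+$.
Let $c=b+1$. All cases are immediate from Section 3, except \eqref{R4} and the
case $a=c$ of \eqref{R2}.

Note that $E_{b;iq}(u)$ has coefficients in $J^+$ when $q<p_c$. By \eqref{P2},
the bracket
\[
B(u,v)=[E_{b;p_b,q}(u),D'_{c;q,1}(v)]
\]
does not depend on $q$. For $q<p_c$ it is congruent to
$E_{b;p_b,q}(u)D'_{c;q,1}(v)$. Hence \eqref{P2} gives, modulo $J^+$,
\[
\bigl(u-v-\sigma_c(p_c-1)\bigr)B(u,v)
=\sigma_cE_{b;p_b,p_c}(u)D'_{c;p_c,1}(v)+(\text{a series in }v).
\]
Replace $u,v$ with $u-\nu_b,v-\nu_c$. The factor on the left becomes $u-v$.
Setting $u=v$ determines the series in $v$, and we obtain \eqref{R2}. The same
argument applied to \eqref{P3} gives
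\[
(u-v)[e_b(u),e_c(v)]=\sigma_ce_b(u)e_c(v)+(\text{series in one variable}).
\]
The coefficient of $u^{-r}v^{-s}$ is \eqref{R4}.
\end{proof}

\subsection{Splitting off one row}
Fix $b$ and $c=b+1$, and let $V\in\cC$. Write $K$ for the kernel of
$\sr:\sC_c(V)\to\sC_b(V)$. For $w\in\sC_c(V)$ and $1<q\le p_c$, invariance under
$\n^0$ gives
\begin{equation}\label{step}
(X_cw)_{(c,q)}=w_{(c,q-1)}+\gamma_qw_{(c,q)}
-\sum_{i\ge q}A_{(c,q),(c,i)}w_{(c,i)}-\sum_{\row y\le b}A_{(c,q),y}w_y,
\end{equation}
where $\gamma_q$ is a scalar.

Let $v\in\Phi(V)$ and $0\le r<p_c$. By \eqref{res} and \eqref{step}, the column
$X_c^r\iota_cv$ lies in $K$, has the entry $v$ at $(c,r+1)$, and has no entries
further to the right. Also, the rightmost nonzero entry of any element of $K$
lies in $\Phi(V)$. Therefore
\begin{equation}\label{K}
K=\bigoplus_{r<p_c}X_c^r\iota_c\Phi(V),\qquad
\pi_cX_c^r\iota_c=\delta_{r,p_c-1}\quad(0\le r<p_c).
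\end{equation}
In particular, $g_c(u)=u^{-p_c}+\cdots$ on $\Phi$, and
$\pi_cG_cX_c^r\iota_c=u^rg_c(u)$ for $r<p_c$.

The map $\sr$ is surjective. Indeed, the obstruction lies in an
$\operatorname{Ext}^1$ from an iterated extension of trivial $\m$-modules, which
vanishes by Proposition \ref{compare}(1). By \eqref{K}, there is a unique section
$\sse$ of $\sr$ with $\pi_cX_c^r\sse=0$ for all $r<p_c$.

By \eqref{res}, the map $\sse X_b-X_c\sse$ takes values in $K$. It is killed by
$\pi_cX_c^r$ for $r<p_c-1$. Hence there is a natural map
$\sj:\sC_b(V)\to\Phi(V)$ such that
\begin{equation}\label{j}
\sse X_b-X_c\sse=\iota_c\,\sj .
\end{equation}

\begin{lemma}\label{fj}
On $\Phi$ we have $f_b(u)=\sj\,G_b(u)\iota_b$.
\end{lemma}

\begin{proof}
Let $w\in\sC_b(V)$ and $w^r=X_c^r\sse w$. Let $\m_{>i}\subset\m^-$ be the span of
the $A_{(c,q),y}$ with $q>i$ and $\row y\le b$. We claim that
\[
w^r_{(c,i)}\in\m_{>i-r}V\qquad(0\le r<i\le p_c).
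\]
For $i=p_c$ the entry is zero. For smaller $i$, use descending induction and
solve \eqref{step} with $q=i+1$ for $w^r_{(c,i)}$. Every term lies in
$\m_{>i-r}V$, because $A_{(c,i+1),(c,l)}$ normalizes $\m_{>i-r}$ for all $l$.
This proves the claim.

In particular, $(\sse w)_{(c,i)}\in\m_{>i}V$. The element $A_{\fst c,(c,i)}$
normalizes $\m_{>i}$. So the entry of \eqref{j} at $\fst c$ gives
\[
\sj w\in\sum_{\row y\le b}A_{\fst cy}w_y+\m^-V .
\]
For $w=G_b(u)\iota_bv$, this sum is $f_b(u)v$. Hence the two operators agree on
$\Phi'=\Phi$.
\end{proof}

\subsection{The mixed relation}
Let $\ve=e_h^{(1)}=A_{\lst h,\lst{h+1}}$. Since $[\m,\ve]\subset\m^+$, the
operator $w\mapsto\ve\cdot w$ preserves $\sC_a^+(V)$ and $\sC_a(V)$. It commutes
with $\sr$. From the definition, \eqref{AA} and \eqref{cov}, we have on columns
of height $a$
\begin{equation}\label{eps}
\begin{gathered}
\pi_a\,\ve\cdot{}=(-1)^{|\ve||a|}\bigl(\ve\pi_a
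-\delta_{a\equiv h+1}\,\sigma_a\pi_{a-1}\bigr),\qquad
\ve\cdot\iota_a=(-1)^{|\ve||a|}\iota_a\ve,\\
\ve\cdot X_a-X_a\,\ve\cdot{}=\pm\delta_{a\equiv h}\,\varpi_{a+1}\pi_a,\qquad
\ve\cdot\varpi_h=\pm\varpi_h\ve\pm\varpi_{h+1}\quad(h>a).
\end{gathered}
\end{equation}
The signs written $\pm$ are constants whose values will not matter.

\begin{proof}[Proof of Proposition \ref{hom}]
It remains to prove \eqref{EF}. We begin with $r=1$, and keep $c=b+1$.

Suppose that $h\not\equiv b$. By \eqref{eps}, we have
$\pi_cX_c^r(\ve\cdot\sse w)=0$ for $r<p_c$. So $\ve\cdot{}$ commutes with
$\sse$. It also commutes with $X_b$, and $\ve\cdot X_c\sse=X_c\,\ve\cdot\sse$
because $\pi_c\sse=0$. By \eqref{j}, it commutes with $\iota_c\sj$. Lemma
\ref{fj} and \eqref{eps} now give $[\ve,f_b(u)]=0$.

Suppose that $h=b$. From \eqref{j} we have
$\sse G_b=G_c\sse+G_c\iota_c\sj G_b$. Together with \eqref{res} and Lemma
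\ref{fj}, this gives
\[
\pi_bG_c\iota_c=-e_bg_c,\qquad \pi_cG_c\sse\iota_b=-g_cf_b,\qquad
\pi_bG_c\sse\iota_b=g_b+e_bg_cf_b ,
\]
where all series are evaluated at $u$.

Put $\ve'=(-1)^{|\ve||c|}\ve\cdot{}$ on $\sC_c(V)$. By \eqref{eps}, it commutes
with $G_c$, and it satisfies $\pi_c\ve'=\ve\pi_c-\sigma_c\pi_b$ and
$\ve'\iota_c=\iota_c\ve$. Hence $\ve g_c=g_c\ve-\sigma_ce_bg_c$, and
\[
\pi_cG_c\,\ve'\sse\iota_b
=-\ve g_cf_b-\sigma_c(g_b+e_bg_cf_b)=-g_c\,\ve f_b-\sigma_cg_b .
\]
On the other hand, $\ve'\sse\iota_b-(-1)^{|\ve|}\sse\iota_b\ve$ takes values in
$K$. By \eqref{K}, the same expression therefore equals
$-(-1)^{|\ve|}g_cf_b\,\ve+g_cP(u)$ for some polynomial $P$ with coefficients in
$\cY$. Comparing the two results, we get
\[
[e_b^{(1)},f_b(u)]=-\sigma_c\,g_c(u)^{-1}g_b(u)-P(u).
\]
The negative powers of $u$ give \eqref{EF} for $r=1$.

Let $\mathsf T$ be the shift $e_b^{(r)}\mapsto e_b^{(r+1)}$, and likewise for
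$f_b$. Suppose that row $a$ and rows $b,b+1$ lie among $n$ consecutive rows. By
\eqref{R2}, conjugation by $g_a(u)$ acts on the $e_b^{(r)}$ as
\begin{equation}\label{Ad}
1-\frac{\sigma_a(\delta_{ab}-\delta_{a,b+1})}{u-\mathsf T},
\end{equation}
and on the $f_b^{(r)}$ as the inverse series. So a linear combination $H_a$ of
the first two coefficients of $\log(u^{p_a}g_a(u))$ satisfies
\[
[H_a,e_a^{(r)}]=e_a^{(r+1)},\qquad [H_a,f_a^{(s)}]=-f_a^{(s+1)}.
\]
This element commutes with all $g$'s, and its adjoint action preserves the span
of the $f_b^{(s)}$ for every $b$. Applying $\operatorname{ad}H_a$ to \eqref{EF}
and using induction on $r$ completes the proof.
\end{proof}

\section{The general case}

We can now state the main result.

\begin{theorem}\label{main}
For every $01$-sequence $\so$ of length $n\ge2$, every $p$ and every level $k$,
there is a homomorphism of graded superalgebras
\[
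Y_p(\so)\longrightarrow\cA\,\widehat\otimes\,U(\W).
\]
If $\alpha\ne0$, its image is dense.
\end{theorem}

We will identify $\cA\,\widehat\otimes\,U(\W)$ with $\cY$, and then show that
the image of the homomorphism in Proposition \ref{hom} is dense.

Say that $y\in\cY$ has the \emph{symbol} $\xi\in\fr$ if, for every finitely
generated $V\in\cC$, it raises the filtration of $\Phi(V)$ by at most
$\hgt\xi+\frac12$ and induces $\xi$ on $\gr\Phi(V)$. We denote elements of
$\fr^\pm$ by their representatives in $\fu^\pm/\m^\pm$.

For $D\ge0$, let $P_D\in\cC$ be the quotient of $U$ by the left ideal generated
by $U_{<-D}$ and the elements $\xi-\chi(\xi)$, $\xi\in\m$. Let $1_D$ be its
generator. Every homogeneous vector of every $\Phi(V)$ is the image of some
$1_D$ under a homogeneous module map. Hence
\begin{equation}\label{lim}
\cY_j=\varprojlim_D\Phi(P_D)_j\quad\text{via }y\mapsto(y1_D)_D .
\end{equation}

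\begin{lemma}\label{basis}
Let $y_\xi\in\cY$ have the symbol $\xi$, where $\xi$ runs over a homogeneous
basis of $\fr$. Order this basis with $\fr^-$ first, $\fr^0$ next and $\fr^+$
last. Consider the ordered supermonomials in the $y_\xi$ whose $\fr^+$-part has
degree $\ge-D$. Applied to $1_D$, they form a basis of $\Phi(P_D)$.
\end{lemma}

\begin{proof}
By the PBW theorem, $\gr P_D$ is the quotient of $\gr U$ by the left ideal
generated by $\m$ and $(\gr U)_{<-D}$. The algebra $\gr U$ is the tensor product
of the Weyl--Clifford algebra of $\m\oplus\m^-\oplus\fa^0$ and the algebra
generated by $\fr$. So the corresponding supermonomials in the $\xi$ give a
basis of $(\gr P_D)^\m=\gr\Phi(P_D)$. The filtration is bounded below in each
degree, and the lemma follows.
\end{proof}

\begin{lemma}\label{symbols}
Let $a<c$ and $1\le r\le p_a$. The coefficients $\cE_{ac}^{(r)}$,
$\cF_{ca}^{(r)}$ and $g_a^{(p_a+r)}$ have the symbols
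\[
A_{(a,p_a+1-r),\lst c},\qquad A_{\fst c,(a,r)},\qquad
-\sum_iA_{(a,i),(a,i+r-1)},
\]
respectively. For $1\le a\le n$, these symbols form a basis of $\fr$.
\end{lemma}

\begin{proof}
Expand $\pi_aX_a^{r-1}\varpi_c$ and $\pi_aX_a^{p_a+r-1}\iota_a$ as sums over
paths of boxes. A step from $x$ to $y$ has filtration degree at most
$\col y-\col x+\frac12$. The only exception is the constant part $1$ of a step
from $(b,i+1)$ to $(b,i)$, whose degree is $\col y-\col x+1$. Every path
contains a step that is not exceptional. So the leading terms come from the
paths with exactly one such step, and they are as stated. For $\cF_{ca}$, apply
$\tau$. The last assertion follows from Section 4.1.
\end{proof}

\begin{proposition}\label{iso}
There is an isomorphism $\FF\otimes H(V)\cong\Phi(V)$, natural in $V\in\cC$. It
induces an isomorphism of superalgebras $\cA\,\widehat\otimes\,U(\W)\cong\cY$.
\end{proposition}

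\begin{proof}
Order the given basis of $\fb$. Lift its element $A_{\fst c,(a,i)}$ to
$\cF_{ca}^{(i)}\in\cY$, and lift each ordered supermonomial $\beta\in\FF$ to the
corresponding product $\tilde\beta\in\cY$. Define
\[
\theta:\FF\otimes H(V)\to\Phi(V),\qquad
\beta\otimes z\mapsto\tilde\beta\,\eta(z).
\]
Let $V$ be finitely generated. By Proposition \ref{compare} and Lemma
\ref{symbols}, $\gr\theta$ is the isomorphism \eqref{SvN2}. So $\theta$ is a
filtered isomorphism. By passing to direct limits, it is an isomorphism for all
$V\in\cC$. Transport of structure gives a homomorphism
$\cA\,\widehat\otimes\,U(\W)\to\cY$.

The ghost bilinear in $\hat\xi$ has filtration degree at most $\hgt\xi$. A
monomial of length $l$ and Kazhdan degree $j$ has filtration degree at most
$j-l/2$. So \eqref{Wmode} shows that $W_\xi$ has the symbol $\xi\in\fz$. By the
description after \eqref{SvN2}, the symbols of the $W_\xi$ and of the generators
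of $\cA$ form a basis of $\fr$.

Let $R_D$ be the quotient of $\cA\otimes U(\W)$ by the closed left ideal
generated by the elements of degree $<-D$. A supercommutator of two modes of
generators of $\W$ is a sum of monomials of smaller total conformal weight, and
it acts on each vector of $R_D$ as a finite sum. By induction on this weight,
$R_D$ is spanned by the supermonomials of Lemma \ref{basis} in the $W_\xi$ and
the generators of $\cA$. That lemma then shows that the map
$R_D\to\Phi(P_D)$, $y\mapsto y1_D$, is bijective. We conclude by \eqref{lim}.
\end{proof}

\begin{lemma}\label{gen}
Suppose that $\alpha\ne0$. In $\cY$, the coefficients of all $\cE_{ac}(u)$ lie in
the subalgebra generated by the $e_b^{(r)}$. The coefficients of all
$\cF_{ca}(u)$ lie in the subalgebra generated by the $f_b^{(r)}$.
\end{lemma}

\begin{proof}
By Remark \ref{tau}, it suffices to prove the first statement for the operators
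on the spaces $V^{\m^+}$. Let $\cY^+$ be the algebra of operators generated by
the $e_b^{(r)}$. We use induction on $c-a$, the case $c-a=1$ being trivial.

Let $\ve=e_c^{(1)}$. By \eqref{eps},
\[
\ve\,\cE_{ac}\pm\cE_{ac}\,\ve=\pm\cE_{a,c+1}
\pm\delta_{a\equiv c}\,\cE_{a,a+1}\cE_{ac}
\pm\delta_{a\equiv c+1}\,\pi_{a-1}G_a\varpi_c .
\]
By \eqref{res}, we have
$\pi_{a-1}G_a\varpi_c=\cE_{a-1,c}-\cE_{a-1,a}\cE_{ac}$.

Put $l=c+1-a$. If $n$ does not divide $l$, the induction hypothesis gives
$\cE_{a,a+l}\in\cY^+[[u^{-1}]]$. If $n$ divides $l$, it gives
\[
\cE_{a,a+l}(u)\pm\cE_{a-1,a-1+l}(u)\in\cY^+[[u^{-1}]]\quad\text{for all }a.
\]
Going once around the cycle, we find
$\cE_{a,a+l}(u)\pm\cE_{a,a+l}(u+\alpha)\in\cY^+[[u^{-1}]]$. If the sign is $+$,
the coefficient of $u^{-r}$ is $2\cE^{(r)}_{a,a+l}$ plus a combination of
earlier coefficients. If the sign is $-$, the coefficient of $u^{-r-1}$ is
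$r\alpha\,\cE^{(r)}_{a,a+l}$ plus such a combination. In either case, induction
on $r$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{hom} and \ref{iso} give the homomorphism. Let $\alpha\ne0$. By
Lemmas \ref{symbols} and \ref{gen}, its image contains elements whose symbols
form a basis of $\fr$. By Lemma \ref{basis}, the image maps onto every
$\Phi(P_D)$. By \eqref{lim}, it is dense.
\end{proof}

\begin{corollary}\label{modules}
Suppose that $\alpha\ne0$. Then $L\mapsto\FF\otimes L$ is an exact, fully
faithful functor from $\W$-modules to $Y_p(\so)$-modules. Every graded submodule
of $\FF\otimes L$ has the form $\FF\otimes L'$. In particular, irreducible
modules go to irreducible modules.
\end{corollary}

\begin{proof}
By density, $Y_p(\so)$ and $\cA\,\widehat\otimes\,U(\W)$ have the same graded
submodules and the same homogeneous maps. Now use the Stone--von Neumann theorem
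for $\cA$.
\end{proof}

\section{Special case: $N=0$ and the AGT relation}

In this section all digits of $\so$ are $0$, so that $M=\sum_{a=1}^np_a$. Put
\[
\epsilon_1=1,\qquad \epsilon_2=-(k+M)/n=-1-\alpha/n .
\]
Choose a number $\mathsf a_x$ for each box $x$ in rows $1,\dots,n$. We assume
that the parameters are \emph{generic}: $\epsilon_2\notin\mathbb Q$, and
$\mathsf a_x-\mathsf a_y\notin\Z+\Z\epsilon_2$ for $x\ne y$. Then $\alpha\ne0$.

We refine the grading by giving $A_{(c,j),(a,i)}$ the \emph{weight}
$\alpha_a+\dots+\alpha_{c-1}$ for $c>a$, and the opposite block the opposite
weight. Here $\alpha_1,\dots,\alpha_n$ is a basis of a lattice, and the indices
are read modulo $n$.

\subsection{The partition function}
Consider tuples $\lambda=(\lambda^x)$ of partitions, indexed by the boxes in rows
$1,\dots,n$. They label the torus fixed points of the affine Laumon spaces of
type $p$, also known as chainsaw quiver varieties \cite{FR,KT}.

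We work in the group ring of $(\Z/n)\times\C$, and call the first coordinate the
\emph{colour}. Put $t_1=[0,\epsilon_1]$ and $t_2=[1,\epsilon_2]$, and let $*$
invert group elements. Set
\begin{gather*}
\mathsf W=\sum_x[\row x,\mathsf a_x],\qquad
\mathsf V_\lambda=\sum_x\sum_{(r,s)\in\lambda^x}[\row x,\mathsf a_x]\,t_1^rt_2^s,\\
\mathsf S_\lambda=\mathsf W-(1-t_1)(1-t_2)\mathsf V_\lambda ,
\end{gather*}
where cells are numbered from $(0,0)$. The tangent character $T_\lambda$ at the
fixed point $\lambda$ is the part of colour $0$ of
\[
\mathsf V_\lambda^*\mathsf W+t_1t_2\mathsf W^*\mathsf V_\lambda
-(1-t_1)(1-t_2)\mathsf V_\lambda^*\mathsf V_\lambda .
\]
Let $\eu(T_\lambda)$ be the product of its weights, and let $n_b(\lambda)$ be the
number of cells of colour $b$. The instanton partition function is
\[
Z(q_1,\dots,q_n)=\sum_\lambda
\frac{q_1^{n_1(\lambda)}\cdots q_n^{n_n(\lambda)}}{\eu(T_\lambda)} .
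\]

Let $\sum_\mu m_\mu[b,\mu]$ be the part of colour $b$ of $\mathsf S_\lambda$, and
define
\[
d_b^\lambda(u)=\prod_\mu(u-\mu-b\alpha/n)^{m_\mu}.
\]
The usual telescoping identity says that $\mathsf S_\lambda$ is the sum of the
addable cells, minus $t_1t_2$ times the sum of the removable cells. Let
$\square=[b,\mu]$ be addable, and put $u_\square=\mu+b\alpha/n$. By genericity,
$d_b^\lambda$ has a simple zero at $u_\square$, while $d_{b+1}^\lambda$ is
regular and nonzero there.

The difference $T_{\lambda+\square}-T_\lambda$ is the part of colour $0$ of
$\square^*\mathsf S_\lambda+t_1t_2\square\,\mathsf S_\lambda^*-1+t_1$. Since
$\sum_\mu m_\mu=p_b$, we obtain
\begin{equation}\label{euler}
\frac{\eu(T_{\lambda+\square})}{\eu(T_\lambda)}
=(-1)^{p_b-1}\,(d_b^\lambda)'(u_\square)\;d_{b+1}^\lambda(u_\square).
\end{equation}

\subsection{Verma modules}
By Lemmas \ref{basis} and \ref{symbols}, the algebra $\Phi(P_0)_0$ is the
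polynomial algebra in the $g_a^{(p_a+r)}$, for $1\le a\le n$ and
$1\le r\le p_a$. It acts on $P_0$ from the right. In this degree $\sC_a=K$, so
$X_a^{p_a}\iota_a$ is a combination of the $X_a^r\iota_a$ with $r<p_a$. By
\eqref{K}, the series $g_a(u)^{-1}$ is therefore a monic polynomial of degree
$p_a$ on $\Phi(P_0)_0$.

Let $V$ be the quotient of $P_0$ obtained by specializing these polynomials to
the $d_a^{\varnothing}(u)$. It is induced from the $\fl$-module $V_0$, which has
a single Whittaker vector $v_0$ up to a scalar. Since $\Phi$ is exact, Lemma
\ref{basis} shows that $\Phi(V)$ has a basis of ordered monomials in the
$\cF_{ca}^{(r)}$, $r\le p_a$, applied to $v_0$. Likewise,
$\mathcal M:=H(V)$ has a basis of ordered monomials in the $W_\xi$,
$\xi\in\fz^-$. Thus $\mathcal M$ is the Verma module of $\W$ with highest weight
$(\mathsf a_x)$, and $\Phi(V)=\FF\otimes\mathcal M$.

\begin{proposition}\label{GT}
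The $Y_p(\so)$-module $\FF\otimes\mathcal M$ is irreducible. It has a basis
$\{v_\lambda\}$ with $g_b(u)v_\lambda=d_b^\lambda(u)^{-1}v_\lambda$. The
operators $e_b(u)$ and $f_b(u)$ remove and add one cell $\square$ of colour $b$,
with matrix coefficients $e_\square/(u-u_\square)$ and
$f_\square/(u-u_\square)$. For a cell $\square$ added to $\lambda$,
\begin{equation}\label{ef}
e_\square f_\square
=-\,d_{b+1}^\lambda(u_\square)\big/(d_b^\lambda)'(u_\square).
\end{equation}
\end{proposition}

\begin{proof}
Let $L$ be a nonzero graded quotient of $\Phi(V)$. By Lemma \ref{gen}, it is
generated from $v_0$ by the $f$'s. Decompose $L$ into joint generalized
eigenspaces for the $g$'s.

For a polynomial $\phi=\sum_r\phi_ru^r$, put
$e_b[\phi]=\sum_r\phi_re_b^{(r+1)}$, and define $f_b[\phi]$ similarly. The
operator $\operatorname{ad}H_b$ multiplies $\phi$ by $\pm u$. So between two
generalized eigenspaces, these operators depend only on a finite jet of $\phi$
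at one point. By \eqref{Ad}, the part of $f_b[\phi]$ at the point
$\mu+b\alpha/n$ changes the eigenvalues as the addition of a cell $[b,\mu]$ does.
The corresponding part of $e_b[\phi]$ has the opposite effect.

Hence all eigenvalues in $L$ come from characters
$\mathsf W-(1-t_1)(1-t_2)\mathsf V$ in which $\mathsf V$ has non-negative
coefficients. The eigenvalues determine $\mathsf V$, because $(1-t_1)(1-t_2)$ is
not a zero divisor.

We show by induction that every $\mathsf V_\lambda$ occurs. Let $v$ be an
eigenvector for $\lambda$, and let $\square$ be an addable cell of colour $b$.
Choose $\phi$ equal to $1$ to high order at $u_\square$, and to $0$ to high order
at the other relevant points. By genericity, $\square$ does not occur in
$\mathsf V_\lambda$, so $e_b[\phi]v=0$. By \eqref{EF},
\[
e_b[\phi]f_b^{(1)}v
=-\Res_{u=u_\square}\frac{d_{b+1}^\lambda(u)}{d_b^\lambda(u)}\;v\ne0 .
\]
So $f_b^{(1)}v$ has a nonzero component belonging to $\lambda+\square$.

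The generating function for the tuples $\lambda$ is
$\prod_{a=1}^n\prod_{c>a}(1-q_a\cdots q_{c-1})^{-p_a}$. This is also the
character of $\Phi(V)$. Hence $L=\Phi(V)$, and all generalized eigenspaces are
one-dimensional. The remaining assertions follow from the formulas above.
\end{proof}

In particular, $\mathcal M$ is irreducible. The localized equivariant cohomology
of the affine Laumon spaces has a basis of fixed points. Proposition \ref{GT}
identifies it with $\FF\otimes\mathcal M$, so that $g_b(u)$ acts by a
tautological class.

\subsection{Whittaker vectors}
Define a character $\zeta$ of $\fu^+$ by $\zeta(A_{\fst a,\lst{a+1}})=1$ for all
$a$, with $\zeta$ vanishing on the other $A_{xy}$. It vanishes on $\m^+$, on
$\n^+$ and on $[\n^0,\fu^+]$. The elements $A_{\fst a,\lst{a+1}}$ lie in $\fz$.
They correspond to the generators of $\W$ of highest conformal weight attached
to the $n$ simple roots.

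A \emph{Whittaker vector} for $\mathcal M$ is a formal sum $w=\sum_\beta w_\beta$
of weight components, with $w_0=v_0$, such that
\[
W_\xi w=\zeta(\xi)w\qquad(\xi\in\fz^+).
\]
A \emph{Whittaker covector} is a linear form $w^*$ on $\mathcal M$, with
$w^*(v_0)=1$, such that
\[
w^*W_\xi=\zeta(\tau\xi)\,w^*\qquad(\xi\in\fz^-).
\]
Each is unique if it exists, because $\mathcal M$ is irreducible.

\begin{theorem}\label{agt}
Let $n\ge2$, let $p_1,\dots,p_n$ be arbitrary, and let the parameters be generic.
The Whittaker vector and covector exist, and they do not depend on the choice of
the generators \eqref{Wmode}. They satisfy
\[
\sum_{\beta=\sum\beta_b\alpha_b}w^*(w_\beta)\,q_1^{\beta_1}\cdots q_n^{\beta_n}
=Z\bigl((-1)^{p_1}q_1,\dots,(-1)^{p_n}q_n\bigr).
\]
\end{theorem}

\begin{proof}
\emph{Construction in $V$.} A nonzero submodule of $V$ has nonzero image under
$\Phi$. So $V$ is irreducible, by Proposition \ref{GT}. Thus $V$ embeds in the
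coinduced module $\bigoplus_j\Hom(U(\fu^+)_{-j},V_0)$.

In each degree, both modules are tensor products of $V_0$ with
finite-dimensional $\fl$-modules of the same dimension. By Kostant \cite{Ko},
taking Whittaker vectors is exact and faithful on such modules, and it sends
$V_0\otimes E$ to a space of dimension $\dim E$. So the embedding is bijective.

The map $y\mapsto\zeta(y)v_0$ on $U(\fu^+)$ therefore gives a formal sum $w$ in
$V$ on which $\fu^+$ acts by $\zeta$ and $\n^0$ acts by $\chi$. Its components
lie in $\Phi(V)$. Since $\zeta(\n^+)=0$, the vector $|0\rangle\otimes w$ is a
cocycle, and $\eta$ sends its class to $w$.

Since $V$ is induced, there is also a unique linear map $\bar w:V\to V_0$ that is
the identity on $V_0$ and satisfies $\bar w\xi=\zeta(\tau\xi)\bar w$ for
$\xi\in\fu^-$. It commutes with $\n^0$ and kills $\m^-V$. So it induces a linear
form $w^*:\Phi'(V)\to\C v_0=\C$. We restrict $w^*$ to $\mathcal M$ by $\eta$.

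\emph{The conditions for $\W$.} Let $\xi\in\fz^+$ lie in the block $(a,c)$, with
$a<c$. Then $\hgt\xi+1\le p_c$. Expand $W_\xi$ in ordered monomials in the
currents, with the factors from $\fu^-$, $\fl$, $\fu^+$ in this order.
Reordering only produces terms of smaller Kazhdan degree. The currents from
$\fu^+$ act on $|0\rangle\otimes w$ by $\zeta$.

By weights, a monomial that acts nontrivially must contain the factors
$A_{\fst b,\lst{b+1}}$ for $b=a,\dots,c-1$. Their total Kazhdan degree is
$p_{a+1}+\dots+p_c$, and all other factors have positive Kazhdan degree. This
forces $c=a+1$ and $\hgt\xi+1=p_c$, and the monomial must be the single factor
$\hat\xi$. So $W_\xi w=\zeta(\xi)w$.

For $\xi\in\fz^-$ in the block $(c,a)$, we have $\hgt\xi+1\le p_a$. After taking
the component along $|0\rangle$ and applying $\bar w$, the currents from $\fu^-$
act on the left by $\zeta\tau$. The required factors now have total Kazhdan
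degree $p_a+\dots+p_{c-1}$. The same argument gives
$w^*W_\xi=\zeta(\tau\xi)w^*$. Both arguments use only \eqref{Wmode}, so the
choice of generators does not matter.

\emph{The pairing.} In height $b$ we have $\varpi_{b+1}w=\iota_bw$. Together with
the analogous identity for $\bar w$, this gives
\[
e_b(u)w=g_b(u)w,\qquad w^*f_b(u)=w^*g_b(u).
\]
Write $w=\sum_\lambda w_\lambda v_\lambda$ and $w^*_\lambda=w^*(v_\lambda)$. Take
the $\lambda$-components of these two identities, and then the residues at
$u_\square$ for an addable cell $\square$ of colour $b$. We get
\[
e_\square\,w_{\lambda+\square}=\frac{w_\lambda}{(d_b^\lambda)'(u_\square)},
\qquad
f_\square\,w^*_{\lambda+\square}=\frac{w^*_\lambda}{(d_b^\lambda)'(u_\square)} .
\]
Multiply these and use \eqref{ef} and \eqref{euler}:
\[
w^*_{\lambda+\square}w_{\lambda+\square}
=-\frac{w^*_\lambda w_\lambda}
{(d_b^\lambda)'(u_\square)\,d_{b+1}^\lambda(u_\square)}
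=(-1)^{p_b}\,\frac{\eu(T_\lambda)}{\eu(T_{\lambda+\square})}\;
w^*_\lambda w_\lambda .
\]
By induction,
$w^*_\lambda w_\lambda=\prod_b(-1)^{p_bn_b(\lambda)}/\eu(T_\lambda)$. Summing
over $\lambda$ proves the theorem.
\end{proof}

\end{document}
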